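# Expanders are the only obstruction to the Dirac–dual Dirac method

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a countable group has a $\gamma$-element if and only if it does not weakly contain an expander. Hence every group without weakly embedded expanders satisfies the strong Novikov conjecture, integrally and with coefficients, and the existence of a $\gamma$-element is a coarse invariant of all countable groups. We also prove the coarse Baum–Connes conjecture for every bounded geometry metric space without weakly embedded expanders. The main new tool is a nonlinear substitute for a coarse embedding into Hilbert space, which exists exactly when there are no expanders.

## 1. Introduction

Throughout, $X$ is a metric space of *bounded geometry*: $\sup_x|B(x,R)|<\infty$ for every $R$. Groups are countable and discrete, and carry a proper left-invariant metric.

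A *$(D,\lambda)$-graph* is a finite graph of degree at most $D$ in which every vertex set $Y$ has edge boundary of size $|\partial Y|\ge\lambda\min(|Y|,|Y^c|)$. Following Gromov [G] (see also [AT1]), $X$ *weakly contains an expander* if there are $D,\lambda,R>0$, $(D,\lambda)$-graphs $\Gamma_n$, and maps $\theta_n:\Gamma_n\to X$ such that

$$d(\theta_n(a),\theta_n(b))\le R\ \text{ for adjacent }a,b,\qquad \max_{x\in X}\frac{|\theta_n^{-1}(x)|}{|\Gamma_n|}\to0. \tag{1}$$

Otherwise we call $X$ *expander-free*.

Let $Z$ be a second countable, locally compact universal proper $G$-space. Let $p_Z^*:KK^G(A,B)\to RKK^G(Z;A,B)$ be the canonical map. The group $G$ *has a $\gamma$-element* if there are a separable proper $G$-$C^*$-algebra $A$ and classes $\eta\in KK^G(\mathbb C,A)$, $\alpha\in KK^G(A,\mathbb C)$ with $p_Z^*(\alpha\circ\eta)=1$.

**Theorem A.** *For a countable group $G$ the following are equivalent.*

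1. *$G$ is expander-free.*
2. *$G$ has a $\gamma$-element.*
3. *$G$ has a dual Dirac morphism in the sense of [MN, EM1].*
4. *The analytic co-assembly map $p_Z^*:KK^G_*(\mathbb C,A)\to RKK^G_*(Z;\mathbb C,A)$ is surjective for every separable proper $A$.*

*In particular, if $G$ is expander-free, then its Baum–Connes assembly map is split injective for all coefficients, and $G$ satisfies the Novikov conjecture.*

**Theorem B.** *Every expander-free metric space of bounded geometry satisfies the coarse Baum–Connes conjecture.*

Both results rest on a theorem in metric geometry. For a countable set $I$, let $V_I$ be the space of finitely supported functions $I\to\mathbb C$, with the Euclidean norm. A map $f:V_I\to V_I$ is *cylindrical* if, for some finite $F\subset I$, it is the projection onto $V_F$ followed by a bounded continuous map $V_F\to V_F$. We then say that $f$ is *supported in $F$*.

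A *fixed-point embedding* of $X$ is a family $(f_x)_{x\in X}$ of cylindrical maps of some $V_I$ such that, for all $x,y,v$,

$$|f_x(v)-f_y(v)|\le\rho_+(d(x,y)),\qquad |v-f_x(v)|^2+|v-f_y(v)|^2\ge\rho_-(d(x,y)). \tag{2}$$

Here $\rho_\pm:[0,\infty)\to[0,\infty)$ are nondecreasing and $\rho_-(t)\to\infty$. Thus nearby points give nearby maps, and distant points give maps with no common approximate fixed point. If the maps $f_x$ are constant, this is a coarse embedding into Hilbert space.

**Theorem C.** *$X$ has a fixed-point embedding if and only if it is expander-free.*

We draw two sets of consequences.

**Corollary D.**

1. *The existence of a $\gamma$-element is a coarse invariant of all countable groups. More generally, it passes from $H$ to $G$ whenever there is a uniformly expansive map $G\to H$ with fibres of bounded cardinality, for example a coarse embedding.*
2. *If $G$ has a $\gamma$-element, then every subset of $G$ satisfies the coarse Baum–Connes conjecture.*
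3. *Gromov's monster groups have no $\gamma$-element. There are closed aspherical manifolds whose fundamental groups have no $\gamma$-element. For these groups the coarse co-assembly map is not an isomorphism.*

**Corollary E.** *Let $Y$ be a Hilbert–Hadamard space (for example a Hadamard manifold), a Banach space with rational Property (H), or a uniformly curved Banach space. Every countable group that coarsely embeds into $Y$ has a $\gamma$-element. Every bounded geometry space that coarsely embeds into $Y$ satisfies the coarse Baum–Connes conjecture.*

### Previous results

Emerson and Meyer [EM1, EM2] proved that the existence of a dual Dirac morphism is a coarse invariant among torsion-free groups with finite-dimensional classifying space. Their criterion is that a coarse co-assembly map be an isomorphism. In [EM2] they remark that the known expander arguments do not appear to apply to this map.

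The basic general positive result concerns coarse embeddings into Hilbert space. Such an embedding implies the coarse Baum–Connes conjecture (Yu [Y2]). For groups it implies the strong Novikov conjecture (Skandalis–Tu–Yu [STY]) and the existence of a $\gamma$-element (Tu [Tu]).

Spaces that embed in this way are expander-free. Arzhantseva and Tessera showed that the converse fails, both for spaces and for groups [AT1, AT2]. The coarse Baum–Connes conjecture for their examples, and for further spaces built from extensions, is due to Deng–Wang–Yu [DWY] and Deng–Guo [DG].

Other target spaces have been treated separately:

- Kasparov and Skandalis constructed $\gamma$-elements for groups acting properly on suitable bolic spaces [KS].
- Kasparov and Yu proved the strong Novikov conjecture for groups that embed into spaces with Property (H) [KY].
- Rational injectivity is known for proper actions on admissible Hilbert–Hadamard spaces [GWY], and for embeddings of finite complexity into sums of Property (H) spaces [TY].
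- The coarse assembly map is injective for subspaces of Hadamard manifolds [SW] and of Property (H) spaces [CWY]. It is bijective for subspaces of $\ell^p$ [WXYZ].

On the negative side, Higson, Lafforgue and Skandalis used expanders to disprove the coarse Baum–Connes conjecture [HLS]. Dranishnikov showed that expanders obstruct the Lipschitz cohomology approach to the Novikov conjecture [D]. The recent preprints [O1, O2] give counterexamples to injectivity of the coarse assembly map and of the reduced assembly map. The second already implies that some group has no $\gamma$-element.

Theorem A determines exactly which groups have one. Theorems A and B also show that every counterexample to the Novikov conjecture, to Baum–Connes injectivity, or to the bounded geometry coarse Baum–Connes conjecture must weakly contain an expander. We do not settle the Novikov conjecture for groups that contain expanders, and we do not claim a converse to Theorem B.

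### Method and credits

To embed a space into Hilbert space, one looks for a random cut that rarely separates nearby points and often separates distant ones. Expander-freeness is too weak to provide this. It does provide the following: if one side of each cut is prescribed *in advance*, then some random sparse cut often puts each point, with boundedly many exceptions, on the other side. We let the signs of the coordinates of $v$ prescribe the sides, and use the resulting random cut to define $f_x(v)$. Since $v\mapsto v-f_x(v)$ has degree one, it defines a Bott element.

Several ingredients have precedents. Convex duality was used to characterize Hilbert space embeddability in [Os, Te]. Parametrized Lipschitz maps appear in [CGM], and nonlinear Bott maps in [KY]. We use the algebra of [HKT], averaging over probability measures as in [STY, TY], and subalgebras generated by Bott homomorphisms as in [GWY]. Section 6 adapts Yu's localization and cutting-and-pasting technique [Y1, Y2]. Degree arguments are combined with the Poincaré inequality in [D, BGL, CCW].

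We use three standard facts about graphs [HLW].

- There are $D_0,\lambda_0>0$ such that $(D_0,\lambda_0)$-graphs exist with every number of vertices.
- In a $(D,\lambda)$-graph, the $k$-neighbourhood of a set of proportion at least $\delta$ has proportion greater than $7/8$, for some $k=k(D,\lambda,\delta)$.
- There is $C=C(D,\lambda)$ such that every map $\xi$ from a $(D,\lambda)$-graph to a Hilbert space satisfies the Poincaré inequality

$$\mathbb E|\xi-\mathbb E\xi|^2\le C\max_{a\sim b}|\xi(a)-\xi(b)|^2. \tag{3}$$

Here $\mathbb E$ is the average over the vertices.

## 2. Proof of Theorem C

In Lemmas 1–3, $X$ is expander-free. For finite $F\subset X$, let $E_R(F)$ be the set of two-element subsets of $F$ of diameter at most $R$. For $U\subset F$, let $\partial U\subset E_R(F)$ consist of the pairs separated by $U$.

**Lemma 1.** *For all $R,\varepsilon>0$ there is an integer $N$ with the following property. Let $F\subset X$ be finite, let $\nu$ be a probability measure on $F$ with all atoms at most $1/N$, and let $m$ be a positive measure on $E_R(F)$ of mass at most $1$. Then some $U\subset F$ satisfies*
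$$\tfrac14\le\nu(U)\le\tfrac34,\qquad m(\partial U)\le\varepsilon.$$

*Proof.* Suppose that, for some $R,\varepsilon$, there is a counterexample $(F,\nu,m)$ for every $N\ge2$. We build a weakly embedded expander by the usual trimming and replacement product constructions.

*Trimming.* Put $\mu(x)=\nu(x)+\sum_{e\ni x}m(e)$, so that $\mu(F)\le3$. Let $\kappa=\varepsilon/3$, and call $U$ *cheap* if $m(\partial U)\le\kappa\mu(U)$. A cheap set has $m(\partial U)\le\varepsilon$, so $\nu(U)\notin[\frac14,\frac34]$.

Choose a maximal cheap set $U$ with $\nu(U)<\frac14$; the empty set is a candidate. Put $W=F\setminus U$. For every partition $W=A\sqcup A'$ into nonempty sets, the mass of the pairs joining $A$ to $A'$ satisfies

$$m(A,A')>\kappa\min(\mu(A),\mu(A')). \tag{4}$$

Indeed, we may assume $\nu(A)\le\frac12$. If (4) failed, then $U\cup A$ would be cheap and have $\nu$-measure less than $\frac34$, hence less than $\frac14$. This contradicts maximality. Since $\nu(W)>\frac34$, the set $W$ has at least two points, and (4) shows that $\mu>0$ on $W$.

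*Replacement.* Let $K$ be large. Replace each $x\in W$ by a $(D_0,\lambda_0)$-graph $C_x$ with $\lceil K\mu(x)\rceil$ vertices. For each $e=\{x,y\}\in E_R(W)$, join $C_x$ to $C_y$ by $\lfloor Km(e)\rfloor$ new edges. By the definition of $\mu$, all the new edges can be chosen to have distinct endpoints. Call the resulting graph $\Gamma$. Its degree is at most $D_0+1$.

For $K$ large enough, (4) gives $|\partial Y|\ge\kappa\min(|Y|,|Y^c|)$ whenever $Y$ is a union of sets $C_x$. Also, for $K$ large,

$$|C_x|/|\Gamma|\ge\nu(x)/4\qquad(x\in W). \tag{5}$$

For an arbitrary vertex set $Y$, let $Y^*$ be the union of those $C_x$ of which $Y$ contains more than half. Put $t=|Y\triangle Y^*|$. Expansion inside the $C_x$ gives $t\le|\partial Y|/\lambda_0$. Since the new edges form a matching, $|\partial Y^*|\le|\partial Y|+t$. Hence

$$\min(|Y|,|Y^c|)\le t+\kappa^{-1}|\partial Y^*|\le\big(\lambda_0^{-1}+\kappa^{-1}(1+\lambda_0^{-1})\big)|\partial Y|.$$

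So $\Gamma$ is a $(D,\lambda)$-graph with $D,\lambda$ independent of $N$.

*Fibres.* The map $\theta:\Gamma\to X$ that collapses $C_x$ to $x$ sends adjacent vertices to points at distance at most $R$. Suppose a fibre has proportion at least $\delta$. Then some ball $B$ of radius $k(D,\lambda,\delta)R$ has preimage of proportion greater than $\frac78$. For large $N$, bounded geometry gives $\nu(B)\le\frac14$. By (5), the complement of that preimage then has proportion at least $\nu(W\setminus B)/4\ge\frac18$, which is impossible.

Thus the largest fibre proportion tends to $0$ as $N\to\infty$. This contradicts expander-freeness. ∎

For $U\subset F$, put $\sigma_U(x)=1$ if $x\in U$ and $\sigma_U(x)=-1$ otherwise. The next lemma is the key step.

**Lemma 2.** *For all $R,\varepsilon>0$ there is $S$ with the following property. For every finite $F\subset X$ and every function $s:2^F\to\{\pm1\}$, there is a probability measure $p$ on $2^F$ such that, with $q_p(x)=p\{U:\sigma_U(x)\ne s(U)\}$:*

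*(i) $p\{U:\sigma_U(x)\ne\sigma_U(y)\}\le\varepsilon$ whenever $d(x,y)\le R$;*

*(ii) $q_p(x)+q_p(y)\ge\frac1{16}$ whenever $d(x,y)\ge S$.*

*Proof.* Take $N$ from Lemma 1 for $(R,\varepsilon/8)$. We first find $p_1$ satisfying (i) such that
$$E=\{x\in F:q_{p_1}(x)<\tfrac18\}$$
has fewer than $N$ points.

If $|F|<N$, take $p_1=\delta_\emptyset$. Otherwise the pairs $(\nu,m)$ of Lemma 1 form a nonempty compact convex set. Consider the bi-affine function

$$\Phi(p;\nu,m)=\sum_x\nu(x)q_p(x)-\varepsilon^{-1}\sum_e m(e)\,p\{U:e\in\partial U\}.$$

Given $(\nu,m)$, take $U$ from Lemma 1. Both $U$ and its complement have $\nu$-measure at least $\frac14$. So $\Phi(\delta_U;\nu,m)\ge\frac14-\frac18$, whatever the value of $s(U)$.

By the minimax theorem, a single $p_1$ satisfies $\Phi(p_1;\nu,m)\ge\frac18$ for all $(\nu,m)$. Taking $m=\delta_e$ gives (i). Taking $m=0$ and $\nu$ uniform on an arbitrary $N$-element set gives $|E|<N$.

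It remains to handle $E$. Put $L=R/\varepsilon$ and $S=NL$. Divide $E$ into clusters by the equivalence relation generated by $d(x,y)\le L$. Each cluster has diameter less than $S$. Let $E'$ be a uniformly random union of clusters, and choose $r$ uniformly in $[0,L]$, independently. Let $p_2$ be the law of
$$U=\{x\in F:d(x,E')\le r\}.$$

This set separates $x$ and $y$ with probability at most $d(x,y)/L$, so $p_2$ satisfies (i). Moreover $U\cap E=E'$. Hence two points $x,y\in E$ with $d(x,y)\ge S$ are separated with probability $\frac12$. When they are separated, one of $\sigma_U(x),\sigma_U(y)$ differs from $s(U)$. So $q_{p_2}(x)+q_{p_2}(y)\ge\frac12$.

The measure $p=(p_1+p_2)/2$ satisfies (i) and (ii). ∎

**Lemma 3.** *For all $R,\varepsilon>0$ there is $S$ with the following property. For every finite $F\subset X$ there are $k$ and continuous maps $f_x:\mathbb C^k\to\mathbb C^k$, for $x\in F$, such that $|f_x(v)|\le1$ and*

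$$|f_x(v)-f_y(v)|\le\varepsilon\quad\text{if }d(x,y)\le R,$$
$$|v-f_x(v)|^2+|v-f_y(v)|^2\ge\tfrac1{64}\quad\text{if }d(x,y)\ge S.$$

*Proof.* Let $S$ and the measures $p^s$ be given by Lemma 2 for $(R,\varepsilon^2/4)$. Put $k=2^{|F|}$, and index the coordinates of $\mathbb C^k$ by the subsets $U\subset F$. Choose $\delta>0$ with $k\delta^2=1/128$. The open sets
$$O_s=\{v:s(U)\operatorname{Re}v_U>-\delta\text{ for all }U\}$$
cover $\mathbb C^k$. Take a subordinate partition of unity $(\psi_s)$ and define

$$p_v=\sum_s\psi_s(v)p^s,\qquad f_x(v)_U=\sigma_U(x)\sqrt{p_v(U)}.$$

Then $|f_x(v)|=1$ and $|f_x(v)-f_y(v)|^2=4p_v\{U:\sigma_U(x)\ne\sigma_U(y)\}$. This gives the upper bound.

Fix $v$ and let $W_x=\{U:\sigma_U(x)\operatorname{Re}v_U<\delta\}$. If $\psi_s(v)>0$ and $\sigma_U(x)\ne s(U)$, then $U\in W_x$. So $p_v(W_x)+p_v(W_y)\ge\frac1{16}$ when $d(x,y)\ge S$.

For $U\in W_x$ we have $\sqrt{p_v(U)}\le|v_U-f_x(v)_U|+\delta$. Squaring and summing gives
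$$p_v(W_x)\le2|v-f_x(v)|^2+\tfrac1{64}.$$
Adding the inequalities for $x$ and $y$ gives the lower bound. ∎

**Proof of Theorem C.** Suppose $X$ is expander-free. Fix $o\in X$ and write $|x|=d(o,x)$. For $n\ge1$, put $L_n=n2^n$, and let $S_n$ come from Lemma 3 for $(n,2^{-n})$.

Let $\phi:\mathbb R\to[0,1]$ be $1$-Lipschitz, equal to $1$ on $[1,3]$, and zero outside $(0,4)$. For $k\ge1$ put $\phi_{n,k}(x)=\phi(|x|/L_n-k)$. Apply Lemma 3 to the ball $B(o,(k+4)L_n)$, with parameters $(n,2^{-n})$. This gives maps $f_x^{n,k}$ of a space $V_{n,k}$. Set $f_x^{n,k}=0$ for $x$ outside that ball. On $V=\mathbb C\oplus\bigoplus_{n,k}V_{n,k}$ define

$$f_x(v)=\Big(|x|,\ \big(\phi_{n,k}(x)f_x^{n,k}(v_{n,k})\big)_{n,k}\Big).$$

Only components with $kL_n<|x|$ can be nonzero, so $f_x$ is cylindrical.

For each $n$, at most eight values of $k$ contribute to $f_x(v)-f_y(v)$. Each contribution has norm at most $2$, and at most $2\cdot2^{-n}$ if $n\ge d(x,y)$. Hence
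$$|f_x(v)-f_y(v)|^2\le d(x,y)^2+32\,d(x,y)+11.$$

For the lower bound, let $M\ge1$ be an integer, and suppose $d(x,y)\ge\max(S_n,5L_n)$ for all $M\le n<2M$. We claim that $|v-f_x(v)|^2+|v-f_y(v)|^2\ge M/64$.

- If $\big||x|-|y|\big|\ge L_M$, the first coordinate contributes at least $L_M^2/2$.
- Otherwise $\min(|x|,|y|)\ge2L_n$ for each of these $n$. With $k=\lfloor\min(|x|,|y|)/L_n\rfloor-1$ we get $\phi_{n,k}(x)=\phi_{n,k}(y)=1$. So each of these $M$ values of $n$ contributes at least $1/64$.

This proves (2).

Conversely, suppose that $(f_x)$ satisfies (2) and $(\theta_n)$ satisfies (1). The average $\mathbb E_af_{\theta_n(a)}$ is cylindrical, so it has a fixed point $v$ by Brouwer's theorem. By (3),
$$\mathbb E_a|v-f_{\theta_n(a)}(v)|^2\le C\rho_+(R)^2.$$
By Markov's inequality and (2), $\theta_n$ maps at least half of $\Gamma_n$ into a set whose diameter is bounded independently of $n$. Such sets have bounded cardinality, contradicting (1). ∎

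## 3. Bott homomorphisms

We recall the algebra of Higson–Kasparov–Trout [HKT] in concrete form. All $C^*$-algebras are regarded as ungraded.

Let $W$ be a finite-dimensional Hermitian space. Let $\mathrm{Cl}(W)$ be the complex Clifford algebra of the underlying real space, with $w=w^*$ and $w^2=|w|^2$. Put
$$\mathcal A(W)=\{a\in C_0([0,\infty)\times W,\ \mathrm{Cl}(\mathbb Re_0\oplus W)):a(0,w)\in\mathrm{Cl}(W)\}.$$

There are injective homomorphisms $j:\mathcal A(W)\to\mathcal A(W\oplus W')$ given by
$$(ja)(s,w,w')=\iota(a(r,w)),\qquad r=\sqrt{s^2+|w'|^2}.$$
Here $\iota$ is the Clifford homomorphism that fixes $W$ and sends $e_0$ to $(se_0+w')/r$. At $r=0$ only its restriction to $\mathrm{Cl}(W)$ is needed. These maps are transitive. Let $\mathcal A(V_I)$ be the inductive limit of the $\mathcal A(V_F)$ over finite $F\subset I$. Permutations of $I$ act on it.

A cylindrical map $f$ defines a homomorphism $\beta_f:C_0(\mathbb R)\to\mathcal A(V_I)$ by functional calculus:
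$$\beta_f(h)(s,v)=h\big(se_0+v-f(v)\big).$$
The formula is read in $\mathcal A(V_F)$ for any $F$ supporting $f$. It is compatible with the maps $j$. We need three properties.

**(B1)** If $h$ is even, then $\beta_f(h)$ is the scalar function $h\big(\sqrt{s^2+|v-f(v)|^2}\big)$. It is therefore central.

**(B2)** Each $h\in C_0(\mathbb R)$ has a modulus of continuity $\omega_h$ such that, for all $t>0$,
$$\|\beta_f(h(\cdot/t))-\beta_{f'}(h(\cdot/t))\|\le\omega_h(\|f-f'\|_\infty/t).$$
Indeed, any two vectors lie in a plane, and $\xi\mapsto h(\xi)$ is uniformly continuous on a plane. One modulus serves for any compact set of functions $h$. In particular, $\beta_f$ is homotopic to $\beta_0$ through the maps $\beta_{\tau f}$, $0\le\tau\le1$.

**(B3)** If a finite group $K$ permutes $I$, then $\beta_0$ is a $KK^K$-equivalence.

To see (B3), let $W=V_F$ with $F$ finite and invariant. Identify $\mathrm{Cl}(W)$ equivariantly with $\mathrm{End}(\Lambda W)$, and let $\epsilon$ be the grading operator of $\Lambda W$. Sending $e_0$ to $\pm\epsilon$ identifies $\mathcal A(W)$ with $C_0(\mathbb R\times W,\mathrm{End}(\Lambda W))$, and $\beta_0(h)$ with $h(s\epsilon+w)$. So $\beta_0:C_0(\mathbb R)\to\mathcal A(W)$ is a $KK^K$-equivalence by equivariant Bott periodicity [K1].

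It follows that the connecting maps between these algebras are $KK^K$-equivalences. The algebras are nuclear and $K$ is finite, so their inductive limit is a homotopy colimit in $KK^K$ [MN, §2.4]. This gives (B3).

Recall that a $G$-$C^*$-algebra $A$ is *proper* if there is a nondegenerate equivariant homomorphism from $C_0(Y)$ to the centre of $M(A)$, for some locally compact proper $G$-space $Y$.

**Lemma 4.** *Let $J\subset\mathbb R$ be a symmetric open interval. Let $\Phi$ be a $G$-invariant set of homomorphisms from $C_0(J)$ to a $G$-$C^*$-algebra, each sending even functions to central elements. Suppose that for all $\phi,\psi\in\Phi$ and even $h\in C_c(J)$ we have $\phi(h)\cdot g\psi(h)=0$ for all but finitely many $g$. Then the images of these homomorphisms generate a proper $G$-$C^*$-algebra $A$.*

*Proof.* The images of the even functions generate an invariant central subalgebra $C_0(Y)\subset A$. It acts nondegenerately because $C_0(J)$ has an even approximate unit. Every compact subset of $Y$ is covered by finitely many sets $\{\phi(h)\ne0\}$ with $h\in C_c(J)$ even, and one $h$ can be used for all of them. By hypothesis, such a set meets only finitely many of its translates. ∎

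## 4. Construction of the $\gamma$-element

We use the following results of Meyer and Nest [MN, §§7–8], for separable algebras.

**(M1)** If a class in $KK^G_*$ becomes invertible on restriction to every finite subgroup, then its image under $p_Z^*$ is invertible.

**(M2)** If $A$ is proper, then $p_Z^*:KK_*^G(A,B)\to RKK_*^G(Z;A,B)$ is bijective for every $B$.

**(M3)** A group with a $\gamma$-element has a dual Dirac morphism. If $G$ has a dual Dirac morphism, then $p_Z^*$ is always surjective, and the Baum–Connes assembly map is split injective for all coefficients.

By (M3), Theorem A reduces to the implications 1 ⇒ 2 and 4 ⇒ 1. We prove the first in this section.

Choose a cut-off function $c:Z\to[0,1]$ and put $c_g(z)=c(g^{-1}z)$. We normalize it so that $\sum_gc_g(z)^2=1$. On each compact subset of $Z$, only finitely many $c_g$ are nonzero.

**Step 1: an equivariant family.** Let $G$ be expander-free. By Theorem C it has a fixed-point embedding $(f_x)_{x\in G}$ on some $V_I$. Let $G$ act on $V_{G\times I}=\bigoplus_{g\in G}V_I$ by left translation of the summands. For $z\in Z$ and $x\in G$ define

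$$f_{z,x}(v)_g=c_g(z)\,f_{g^{-1}x}\big(v_g/c_g(z)\big),$$

with value $0$ when $c_g(z)=0$.

For fixed $x$ and for $z$ in a compact set, these maps are uniformly bounded, supported in one finite subset of $G\times I$, and jointly continuous in $(z,v)$. Continuity at the points where $c_g(z)=0$ follows from boundedness of $f_{g^{-1}x}$. We also have $f_{kz,kx}(kv)=kf_{z,x}(v)$ for $k\in G$.

Apply (2) to the points $g^{-1}x$, $g^{-1}y$ and the vector $v_g/c_g(z)$. Multiply the second inequality, and the square of the first, by $c_g(z)^2$, and sum over $g$. This shows that, for every $z$, the family $(f_{z,x})_x$ satisfies (2) with the same functions $\rho_\pm$.

**Step 2: a proper algebra.** Put $B=\mathcal A(V_{G\times I})$ and define
$$\beta_x:C_0(\mathbb R)\to C_b(Z,B),\qquad\beta_x(h)(z)=\beta_{f_{z,x}}(h).$$
For $h\in C_c(\mathbb R)$, continuity in $z$ follows from Step 1, and the general case follows by approximation. We have $k\beta_x(h)=\beta_{kx}(h)$.

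Let $A\subset C_b(Z,B)$ be the separable $G$-$C^*$-algebra generated by the images of all the $\beta_x$. If $h$ is even and supported in $[-t,t]$, then (B1) and (2) give
$$\beta_x(h)\beta_y(h)=0\quad\text{whenever }\rho_-(d(x,y))>2t^2.$$
So $A$ is proper by Lemma 4.

**Step 3: the class $\eta$.** Choose even functions $u_n\in C_c(\mathbb R,[0,1])$ equal to $1$ on $[-n,n]$. For $h\in C_c(\mathbb R)$, the upper bound in (2) gives $\beta_x(u_n)\beta_y(h)=\beta_y(h)$ for large $n$. So $(\beta_x(u_n))_n$ is an approximate unit of $A$, and $\beta_x$ extends to a homomorphism $C_b(\mathbb R)\to M(A)$.

Let $\chi(t)=t/\max(1,|t|)$ and $F_x=\beta_x(\chi)$. Then $F_x$ is self-adjoint, $1-F_x^2\in A$, and $kF_x=F_{kx}$. We claim that $F_x-F_y\in A$.

Write $\xi_x=se_0+v-f_{z,x}(v)$ and $\rho=\rho_+(d(x,y))$. The element $(F_x-F_y)\beta_x(u_n)\in A$ is given pointwise by
$$\big(\chi(\xi_x)-\chi(\xi_y)\big)u_n(|\xi_x|).$$
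We have $|\chi(\xi_x)-\chi(\xi_y)|\le2\rho/|\xi_x|$ whenever $|\xi_x|\ge1+\rho$. So these elements form a norm Cauchy sequence. Its strict limit is $F_x-F_y$, which proves the claim.

Thus $\eta=[A,F_e]$ is a class in $KK_1^G(\mathbb C,A)$.

**Step 4: the class $\alpha$.** Let $b=[B,\beta_0(\chi)]\in KK^G_1(\mathbb C,B)$. By (B3) and (M1), $p_Z^*(b)$ is invertible.

Define $\mathrm{ev}:C_0(Z,A)\to C_0(Z,B)$ by $\mathrm{ev}(a)(z)=a(z)(z)$. This homomorphism is equivariant and $C_0(Z)$-linear. It is nondegenerate because $\beta_{f_{z,e}}(u_n)$ is an approximate unit of $B$, locally uniformly in $z$. Hence $[\mathrm{ev}]\circ p_Z^*(\eta)$ is represented by the module $C_0(Z,B)$ with the operator $z\mapsto\beta_{f_{z,e}}(\chi)$.

The maps $f_{z,e}$ are uniformly bounded for $z$ in a compact set. The estimate of Step 3 therefore shows that
$$z\mapsto\beta_{f_{z,e}}(\chi)-\beta_0(\chi)$$
is a continuous $B$-valued function. After multiplication by any function in $C_0(Z)$ it becomes a compact operator on $C_0(Z,B)$. Consequently
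$$[\mathrm{ev}]\circ p_Z^*(\eta)=p_Z^*(b).$$

By (M2) there is $\alpha\in KK^G_1(A,\mathbb C)$ with $p_Z^*(\alpha)=p_Z^*(b)^{-1}\circ[\mathrm{ev}]$. Then $p_Z^*(\alpha\circ\eta)=1$. Replacing $A$ by its suspension makes both classes even. So $G$ has a $\gamma$-element. ∎

## 5. Expanders obstruct

**Proposition 5.** *Suppose that $G$ weakly contains an expander and that $A$ is a separable proper $G$-$C^*$-algebra. Then the forgetful map $KK_1^G(\mathbb C,A)\to K_1(A)$ is zero.*

*Proof.* Take a cycle $(E,F)$ in which $F$ is a self-adjoint contraction and $1-F^2$ and all $gF-F$ lie in $\mathbb K(E)$. Choose a continuous approximate unit $(u_t)_{t\ge0}$ of $\mathbb K(E)$ with $\|gu_t-u_t\|\to0$ for each $g$ [K2, §1]. Put
$$w_t=-\exp\big(i\pi(1-u_t)F(1-u_t)\big)\in1+\mathbb K(E).$$
This is a continuous path of unitaries, and $\|gw_t-w_t\|\to0$ for each $g$. Its class in $K_1(\mathbb K(E))$ maps, up to sign, to the class of $(E,F)$ in $K_1(A)$. We show that $[w_t]=0$.

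With $\theta_n$ as in (1), put
$$w_{n,t}=\mathbb E_a\,\theta_n(a)w_t,\qquad\delta(t)=\max_{d(e,g)\le R}\|gw_t-w_t\|.$$
Work in a faithful representation, and apply (3) to the map $a\mapsto(\theta_n(a)w_t)\xi$. This gives
$$|\xi|^2-|w_{n,t}\xi|^2\le C\delta(t)^2|\xi|^2.$$
The same inequality holds for $w_{n,t}^*$. So there is $t_0$, independent of $n$, such that $w_{n,t}$ is invertible for all $t\ge t_0$. For fixed $n$, we have $\|w_{n,t}-w_t\|\to0$ as $t\to\infty$. Therefore
$$[w_{n,t_0}]=[w_{t_0}]\quad\text{for every }n.$$

It remains to show that $w_{n,t_0}\to1$ as $n\to\infty$. We show that $\mathbb E_a\,\theta_n(a)k\to0$ for every $k\in\mathbb K(E)$.

Let $A$ be proper over $Y$. Then $C_0(Y)$ acts centrally and nondegenerately on $\mathbb K(E)$. So it suffices to treat elements $\phi k$, where $k$ is a self-adjoint contraction and $\phi\in C_c(Y,[0,1])$. Since $-\phi\le\phi k\le\phi$, we get

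$$\|\mathbb E_a\,\theta_n(a)(\phi k)\|\le\|\mathbb E_a\,\theta_n(a)\phi\|_\infty\le M\max_g\frac{|\theta_n^{-1}(g)|}{|\Gamma_n|}.$$

Here $M$ is the finite number of elements $g$ for which $g\operatorname{supp}\phi$ meets $\operatorname{supp}\phi$. The right side tends to $0$ by (1). ∎

**Proof of 4 ⇒ 1 in Theorem A.** Regard each unit vector $\xi\in V_G$ as a constant cylindrical map. Put $J=(-\frac12,\frac12)$, and let $A\subset\mathcal A(V_G)$ be generated by all the $\beta_\xi(C_0(J))$.

For unit vectors $\xi,\xi'$ we have $|\xi-g\xi'|=\sqrt2$ for all but finitely many $g$. So $A$ is proper, by (B1) and Lemma 4.

The map $z\mapsto\xi(z)=(c_g(z))_g$ is continuous and equivariant. The homomorphisms $\beta_{\xi(z)}:C_0(J)\to A$ therefore define a class $\kappa\in RKK^G_1(Z;\mathbb C,A)$. Its fibre at a point $z$ is an element of $K_1(A)$. This element is nonzero, because by (B2) and (B3) it maps to a generator of $K_1(\mathcal A(V_G))\cong\mathbb Z$.

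If condition 4 holds, then $\kappa=p_Z^*(y)$ for some $y\in KK^G_1(\mathbb C,A)$. This $y$ has nonzero image in $K_1(A)$. By Proposition 5, $G$ is expander-free. Theorem A is proved. ∎

## 6. The coarse Baum–Connes conjecture

### 6.1. Localization algebras

Let $Q$ be the set of finitely supported probability measures on $X$ with rational values. For a separable $C^*$-algebra $A$, consider adjointable operators on the Hilbert module $\ell^2(Q)\otimes\ell^2(\mathbb N)\otimes A$, written as matrices indexed by $Q$. We call $\ell^2(\mathbb N)$ the *multiplicity space*. For finite $F\subset X$, let $1_F$ be the projection corresponding to the measures supported in $F$.

A bounded, uniformly continuous path $(T(r))_{r\ge0}$ of such operators with $T(0)=0$ is *controlled* if:

- **(a)** for some $\ell$, $T(r)_{zz'}=0$ unless $\operatorname{supp}z\cup\operatorname{supp}z'$ has diameter at most $\ell$;
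- **(b)** for some function $\omega$ with $\omega(r)\to0$ as $r\to\infty$, $T(r)_{zz'}=0$ unless $\|z-z'\|_1\le\omega(r)$;
- **(c)** $1_FT(r)1_F$ is compact for all finite $F$ and all $r$.

Controlled paths form a $*$-algebra. Let $\mathcal L(A)$ be its closure in the supremum norm.

The algebra $\mathcal L(\mathbb C)$ is the inductive limit of Yu's algebras $C^*_{L,0}(P_\ell X)$ over the Rips complexes of $X$. By [Y1, QR] (see also [WY, Chapter 7]), *the coarse Baum–Connes conjecture holds for $X$ if and only if $K_*(\mathcal L(\mathbb C))=0$.*

We give the vanishing arguments below for $K_1$. The multiplicity space absorbs matrices, so each class is represented by an invertible $1+T$ with $T$ controlled. For $K_0$, tensor all the algebras with $C_0(\mathbb R)$ and let $T$ be a finite sum of elementary tensors. The same formulas then apply, with estimates uniform in the extra variable.

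**Lemma 6.** *The functor $A\mapsto K_*(\mathcal L(A))$ factors through $KK$.*

*Proof.* Homomorphisms act entrywise, and they act contractively because $\|T(r)\|=\sup_F\|1_FT(r)1_F\|$.

The functor is stable. Indeed, $\mathcal L(A\otimes\mathbb K)\cong\mathcal L(A)$, and the corner embedding becomes conjugation by an isometry of the multiplicity space. This isometry is a multiplier, so conjugation by it is the identity on $K$-theory.

The functor is split exact. Let $\pi:A\to A/J$ have a section $\sigma$. If $T\in\ker\mathcal L(\pi)$ is approximated by a controlled path $T'$, then it is also approximated by $T'-\sigma\pi(T')\in\mathcal L(J)$. So the kernel is $\mathcal L(J)$.

By Higson's theorems, a stable split exact functor is homotopy invariant [H2] and factors through $KK$ [H1]. ∎

An *orthogonal family* $\mathcal J=(J_i,x_i)_i$ consists of pairwise orthogonal closed ideals $J_i\subset A$ and points $x_i\in X$, with $i\mapsto x_i$ finite-to-one. A controlled path is *subordinate* to $\mathcal J$ if, for some $R$ and all $r,z,z'$,
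$$T(r)_{zz'}\in\mathbb K\otimes\sum\{J_i:\operatorname{supp}z\subset B(x_i,R)\}.$$
By (a), the closure $\mathcal L(\mathcal J)$ of the subordinate paths is an ideal in $\mathcal L(A)$.

### 6.2. An Eilenberg swindle

Let $\mathfrak A$ be $\mathcal L(A)$ or $\mathcal L(\mathcal J)$. Call a family $(T_\tau)_{\tau\ge0}$ in $\mathfrak A$ *evanescent* if it is a limit, uniformly in $\tau$, of families with the following properties:

- $(\tau,r)\mapsto T_\tau(r)$ is bounded and uniformly continuous;
- each $T_\tau$ is controlled, and subordinate if $\mathfrak A=\mathcal L(\mathcal J)$, with $\ell,\omega,R$ independent of $\tau$;
- $\|1_FT_\tau(r)1_F\|\to0$ as $\tau\to\infty$, for each $r$ and each finite $F$.

**Lemma 7.** *Let $y_\tau\in1+\mathfrak A$ be invertible, with $\sup_\tau\|y_\tau^{-1}\|<\infty$. If $(y_\tau-1)$ is evanescent, then $[y_0]=0$ in $K_1(\mathfrak A)$.*

*Proof.* Identify the multiplicity space with a countable direct sum of copies of itself. For $s\in[0,1]$ put $Y_s=\bigoplus_{k\ge0}y_{k+s}$. The three properties show that $Y_s\in1+\mathfrak A$; the third is what gives (c). The path $s\mapsto Y_s$ is continuous and consists of invertibles. Conjugation by isometries of the multiplicity space does not change $K$-classes, so
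$$[Y_1]=[Y_0]=[y_0]+[Y_1].\qquad∎$$

**Lemma 8.** *For every orthogonal family, $K_*(\mathcal L(\mathcal J))=0$.*

*Proof.* Fix $R$ and let $Q_i=\{z\in Q:\operatorname{supp}z\subset B(x_i,R)\}$. Consider the bounded, uniformly equicontinuous families of paths
$$T_i:[0,\infty)\to\mathbb K(\ell^2(Q_i)\otimes\ell^2(\mathbb N))\otimes J_i$$
that vanish at $0$ and satisfy (b) with a common $\omega$. The sum $\sum_iT_i$ is locally finite. By orthogonality, it is a subordinate path of norm $\sup_i\|T_i\|$. Let $\mathcal P_R$ be the closure of the algebra of these sums.

Taking $J_i$-components shows that every subordinate path lies in some $\mathcal P_R$. So it suffices to show that each invertible $u\in1+\mathcal P_R$ is trivial in $K_1(\mathcal L(\mathcal J))$. We do this by contracting $Q_i$ to $\delta_{x_i}$.

For integers $k,n\ge0$ put
$$\phi_k(\tau)=\sqrt{\max(0,1-|\tau-k|)},\qquad s_{k,n}=\min\Big(1,\frac k{n+1}\Big),$$
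$$h^i_{k,n}(z)=(1-s_{k,n})\delta_{x_i}+s_{k,n}z.$$
Note that $\sum_k\phi_k^2=1$ on $[0,\infty)$. Choose isometries $S_{k,n,z}$ of the multiplicity space with mutually orthogonal ranges. Define isometries of $\ell^2(Q_i)\otimes\ell^2(\mathbb N)$ by

$$W^i_{\tau,r}(e_z\otimes\xi)=\sum_{k,n}\phi_k(\tau)\phi_n(r)\;e_{h^i_{k,n}(z)}\otimes S_{k,n,z}\xi.$$

Define $W'_{\tau,r}$ by the same formula with $e_z$ in place of $e_{h^i_{k,n}(z)}$. Both are uniformly continuous in $(\tau,r)$, uniformly in $i$.

The numbers $s_{k,n}$ that occur for a given $(\tau,r)$ differ by at most $2/r$. So conjugation by $W^i_{\tau,r}$ increases $\omega(r)$ by at most $4/r$. Conjugating the components $T_i(r)$ by $W^i_{\tau,r}$, respectively by $W'_{\tau,r}$, therefore defines endomorphisms $\alpha_\tau$ and $\alpha'_\tau$ of $\mathcal P_R$.

We have $W^i_{\tau,r}=W'_{\tau,r}$ when $\tau\ge r+3$. Hence the family
$$\alpha_\tau(u)\alpha'_\tau(u)^{-1}-1=\big(\alpha_\tau(u)-\alpha'_\tau(u)\big)\alpha'_\tau(u^{-1})$$
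is evanescent. Lemma 7 gives $[\alpha_0(u)]=[\alpha'_0(u)]$. The latter class is $[u]$, since $\alpha_0'$ is conjugation by an isometric multiplier.

Finally, the $i$-th component of $\alpha_0(u)-1$ has only the matrix entry $(\delta_{x_i},\delta_{x_i})$. So (b) holds with $\omega=0$. Lemma 7 therefore applies to
$$y_\tau(r)=\alpha_0(u)(\max(r-\tau,0)),$$
and gives $[\alpha_0(u)]=0$. ∎

### 6.3. Proof of Theorem B

Let $(f_x)$ be a fixed-point embedding of $X$ on $V$, and put $A=M_2(C_0(\mathbb R)\otimes\mathcal A(V))$.

Choose a Bott projection $p:\mathbb R^2\to M_2(\mathbb C)$ that equals a constant rank one projection $q$ outside $(-1,1)^2$. For $t\ge1$, let $p_t(a,b)=p(a,b/t)$. Define projections
$$p_t(x)=q+(\mathrm{id}\otimes\beta_{f_x})(p_t-q)\in q+A.$$
They are uniformly continuous in $t$, uniformly in $x$. By (B2) and (2), for every $\ell$,

$$\sup_{d(x,y)\le\ell}\|p_t(x)-p_t(y)\|\to0\quad\text{as }t\to\infty. \tag{6}$$

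Fix $o\in X$. Let $u=1+T$ be invertible, with $T\in\mathcal L(\mathbb C)$ controlled, and write $u^{-1}=1+T'$.

By (B2) and (B3), the class $[p_t(o)]-[q]\in KK(\mathbb C,A)$ is a $KK$-equivalence. It is the difference of two homomorphisms from $\mathbb C$ to the split extension $A+\mathbb Cq$. By Lemma 6 it induces an isomorphism $K_1(\mathcal L(\mathbb C))\to K_1(\mathcal L(A))$, which sends $[u]$ to

$$\big[(1+Tp_t(o))(1+Tq)^{-1}\big]. \tag{7}$$

It therefore suffices to show that the class (7) vanishes for one value of $t$.

**Step 1: let the base point vary.** Choose $\bar z\in\operatorname{supp}z$ for each $z\in Q$. Let $P_t$ be the diagonal projection with entries $p_t(\bar z)$.

Decompose $T(r)$ into blocks $T(r)_{xy}$ according to the map $z\mapsto\bar z$. These blocks vanish when $d(x,y)>\ell$, so each row and each column has boundedly many nonzero blocks. The blocks of $[T(r),P_t]$ are $T(r)_{xy}\otimes(p_t(y)-p_t(x))$. So (6) gives $\|[T,P_t]\|\to0$. By approximation, $\|[T',P_t]\|\to0$ as well.

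We have
$$(1+TP_t)(1+T'P_t)=1+T[P_t,T']P_t,$$
and similarly in the other order. So $1+TP_t$ is invertible, with uniformly bounded inverse, for all $t$ at least some $t_0$. For such $t$,

$$(1+TP_t)(1+Tp_t(o))^{-1}-1=T\,(P_t-p_t(o))\,(1+T'p_t(o)).$$

With $t=t_0+\tau$, this family is evanescent in $\mathcal L(A)$. To see this, approximate $T'$ by a controlled path. A compression by $1_F$ then involves only finitely many of the differences $p_t(x)-p_t(o)$. Each of them lies in $A$ and tends to $0$ by (6).

By Lemma 7, the class (7) for $t=t_0$ is represented by
$$w=(1+TP_{t_0})(1+Tq)^{-1}=1+T(P_{t_0}-q)(1+T'q).$$

**Step 2: localize.** Let $J_x\subset A$ be the closed ideal generated by $p_{t_0}(x)-q$. Choose an even $h\in C_c(\mathbb R)$ equal to $1$ on $[-t_0,t_0]$. The central multiplier $\beta_{f_x}(h)$ acts as the identity on $J_x$. By (B1) and the lower bound in (2), there is $S$ such that $J_xJ_y=0$ whenever $d(x,y)>S$.

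Call an orthogonal family $(I_i,x_i)$ *good* if $I_i\subset J_{x_i}$ for all $i$. If $\mathcal J=(I_i,x_i)$ and $\mathcal J'=(I'_j,x'_j)$ are good, then so is
$$\mathcal J\wedge\mathcal J'=(I_i\cap I'_j,\ x_i)_{d(x_i,x'_j)\le S}.$$
Moreover,
$$\mathcal L(\mathcal J)\cap\mathcal L(\mathcal J')=\mathcal L(\mathcal J\wedge\mathcal J').$$
The inclusion $\supset$ is immediate. For the other inclusion, the intersection of two ideals is the closed span of their products. A product of paths subordinate to $\mathcal J$ and to $\mathcal J'$ is subordinate to $\mathcal J\wedge\mathcal J'$.

Intersections of closed ideals distribute over sums. So Lemma 8, the Mayer–Vietoris sequence and induction on the number of summands show that every finite sum of ideals $\mathcal L(\mathcal J)$, with $\mathcal J$ good, has zero $K$-theory.

By bounded geometry, we can partition $X=X_1\sqcup\dots\sqcup X_m$ so that distinct points of each $X_c$ are more than $S$ apart. The families $\mathcal J_c=(J_x,x)_{x\in X_c}$ are good. The columns of $T(P_{t_0}-q)$ indexed by those $z$ with $\bar z\in X_c$ form a path subordinate to $\mathcal J_c$. Since $1+T'q$ is a multiplier of $\mathcal L(A)$,
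$$w-1\in\mathcal L(\mathcal J_1)+\dots+\mathcal L(\mathcal J_m).$$

This ideal has zero $K$-theory. Hence $[w]=0$, and so $[u]=0$. Thus $K_*(\mathcal L(\mathbb C))=0$, which proves Theorem B. ∎

## 7. Proofs of the corollaries

**Corollary D.** A map is uniformly expansive if, for each $R$, it sends pairs at distance at most $R$ to pairs at bounded distance. Composing the maps in (1) with such a map preserves (1), provided its fibres have bounded cardinality. So part 1 follows from Theorem A.

Subsets of expander-free spaces are expander-free. So part 2 follows from Theorems A and B.

Gromov's groups weakly contain expanders [G, AD], and Sapir embedded such groups in fundamental groups of closed aspherical manifolds [S]. By Theorem A, none of these groups has a dual Dirac morphism. For a group with finite classifying space, having one is equivalent to bijectivity of the coarse co-assembly map [EM1, Theorem 2]. This proves part 3. ∎

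**Corollary E.** Let $\theta$ map a $(D,\lambda)$-graph to $Y$, sending adjacent vertices to points at distance at most $L$. It suffices to show that half of the vertices land in a ball whose radius depends only on $Y,D,\lambda,L$. Every bounded geometry space that coarsely embeds into $Y$ is then expander-free, and Theorems A and B apply. These concentration arguments are known, and we recall them.

*Hilbert–Hadamard spaces* (compare [G, IN]). These are complete CAT(0) spaces whose tangent cones embed isometrically into Hilbert spaces. Let $y$ be the barycentre of $\theta$. Regard $T_yY$ as a convex cone in a Hilbert space, and put $\xi=\log_y\circ\,\theta$.

The first variation formula gives $\langle\mathbb E\xi,v\rangle\le0$ for all $v\in T_yY$. Taking $v=\mathbb E\xi$ gives $\mathbb E\xi=0$. The map $\log_y$ is $1$-Lipschitz and preserves distance from $y$. So (3) gives $\mathbb E_a\,d(\theta(a),y)^2\le CL^2$.

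*Rational Property (H)* (compare [BGL, CCW]). There are increasing finite-dimensional subspaces $Y_n$ with dense union. There is also a uniformly continuous map $\psi$ from the unit sphere of that union to the unit sphere of a Hilbert space. It sends the sphere of each $Y_n$, with nonzero degree, to the sphere of a subspace of the same dimension.

The map $\Psi(v)=\min(1,\|v\|)\,\psi(v/\|v\|)$, with $\Psi(0)=0$, is uniformly continuous. After a small perturbation, $\theta$ takes values in some $Y_n$. For any $t>0$, the map $y\mapsto\mathbb E_a\Psi(\theta(a)/t-y)$ has nonzero degree on large spheres of $Y_n$, so it has a zero $y$.

If $t$ is large in terms of $\Psi,D,\lambda,L$, then (3) gives $\mathbb E_a|\Psi(\theta(a)/t-y)|^2\le\frac12$. So at least half of the vertices satisfy $\|\theta(a)-ty\|<t$.

*Uniformly curved spaces.* Here (3) holds for $Y$-valued maps, with a constant that also depends on $Y$ [P, Chapter 3]. ∎
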